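# A Lê–Ramanujam theorem for map germs from $\mathbb C^n$ to $\mathbb C^{n+1}$, and equimultiplicity of the images

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f:(\mathbb C^n,0)\to(\mathbb C^{n+1},0)$ be finitely determined and unstable. We prove that a one-parameter unfolding of $f$ is topologically trivial if and only if its image Milnor number is constant. This holds for every $n\ge2$ in corank one, and for $n\le 3$ in any corank; it was known for $n=2$. We also prove that the images in such a family have constant multiplicity, which is new already for $n=2$.

## 1. Introduction

Let $f:(\mathbb C^n,0)\to(\mathbb C^{n+1},0)$, $n\geq 2$, be $\mathcal A$-finitely determined. An *unfolding* is a holomorphic germ $F(x,t)=(f_t(x),t)$ with $t\in\mathbb C$, $f_0=f$ and $f_t(0)=0$. It is *topologically trivial* if $F=\Psi\circ(f\times\mathrm{id})\circ\Phi^{-1}$ for homeomorphism germs $\Phi,\Psi$ which preserve $t$, fix the $t$-axis, and are the identity at $t=0$.

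If $f$ has corank one or $n<15$, the image of a stable perturbation of $f$ is homotopy equivalent to a bouquet of $n$-spheres. Their number is Mond's *image Milnor number* $\mu_I(f)$; see [MN].

### Previous results

For $n=2$, Callejas-Bedregal, Houston and Ruas [CHR] and Fernández de Bobadilla and Pe Pereira [FP] showed that $F$ is topologically trivial exactly when the Milnor number of the double point curve is constant. This is equivalent to constancy of $\mu_I$ [CHR, Theorem 5.2].

For $n\ge3$, the known criteria require more. Damon [Da] assumes weighted homogeneity. Gaffney [Ga] assumes constancy of the polar multiplicities of all strata. In corank one, Houston [Ho] and Giménez Conejero and Nuño-Ballesteros [GN3] reduce these to shorter sequences of invariants, which control the stronger property of Whitney equisingularity. Constancy of $\mu_I$ alone was known to imply, in corank one, that $F$ is excellent in Gaffney's sense [GN1].

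Equimultiplicity of the images in a topologically trivial unfolding is a case of Zariski's multiplicity question for families of non-isolated singularities. For $n=2$ it was asserted in [CHR] and [Ru], both times together with a Whitney equisingularity statement that Ruas and Silva later disproved [RS]. Silva [Si] proved special cases. Fernández de Bobadilla and Pełka [BP] proved that $\mu$-constant families of *isolated* hypersurface singularities are equimultiple. Massey [Mas] extended this to certain non-isolated families with constant Lê numbers.

### New results

**Theorem A.** *Let $f$ be finitely determined and not stable. Assume that $f$ has corank one, or that $n\le3$. For an unfolding $F$ of $f$ the following are equivalent:*

1. *$\mu_I(f_t)$ is constant for small $t$;*
2. *$F$ is topologically trivial.*

**Theorem B.** *Under the hypotheses and equivalent conditions of Theorem A, the multiplicity at $0$ of the image of $f_t$ is constant.*

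Stable germs must be excluded: moving the origin off a cross-cap point keeps $\mu_I=0$. We prove (2)⇒(1) whenever $\mu_I$ is defined. We do not settle (1)⇒(2) when $n\ge4$ and the corank is at least two.

The proof also gives the following.

**Corollary C.** *A one-parameter family of two-dimensional isolated complete intersection singularities (ICIS) with constant Milnor number is topologically trivial as a family of pointed spaces.*

Dimension two is the case omitted by Lê–Ramanujam [LR] and Parameswaran [Pa]. For hypersurfaces it was recently settled in [OAI].

We trivialize one stratum at a time. If the boundary of a stratum is cut out by one function, and an Euler characteristic vanishes, that function extends the trivialization across the stratum (§2). The same functions turn the equation of the image into a $\mu$-constant family of isolated singularities (§3). In corank one the functions are resultants (§6). For two-dimensional strata the minimal model program supplies them (§4).

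## 2. Stratified families

Analytic objects are germs at the origin of $\mathbb C^p\times\mathbb C$, with coordinates $(y,t)$. We represent them near $\Omega=\mathbb B\times\Delta$, where $\mathbb B$ is a closed ball of small radius $\varepsilon$ and $\Delta$ is a much smaller closed disc. Put $T=\{0\}\times\Delta$.

For a constructible set $A$ with fibres $A_t$, put
$$e(A)=\chi_c(A_t),\qquad t\ne0 .$$
This nearby Euler characteristic is additive, independent of the embedding, and compatible with proper push-forward of constructible functions.

A *stratified family* is an analytic set $Z\supset T$ with a finite complex analytic Whitney stratification of $Z\setminus T$, such that $t$ is a submersion on each stratum. Strata are equidimensional but need not be connected. For a stratum $S$ write $\partial S=\overline S\setminus S$ and $T^v_zS=T_zS\cap\ker dt$. **Critical points are always taken on the fibres $S_t$.**

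Call $S$ *principal* if $\partial S=\overline S\cap\{h=0\}$ for a holomorphic function $h$. A Whitney stratification in which $\{h=0\}$ is a union of strata satisfies Thom's $a_h$ condition [BMM, Théorème 4.2.1]. Since $t$ is a submersion on strata, this gives:

**(A)** If $z_\nu\in S$ tends to a point $z$ of a stratum $S'\subset\partial S$, then every vector of $T^v_zS'$ is a limit of vectors in $T^v_{z_\nu}S\cap\ker dh$. Moreover, $h$ has no critical points on $S$ near $z$.

**Lemma 1.** *Let $\varphi:Y\to\Omega$ be finite and let $h$ be holomorphic on $Y$. If $\varphi^{-1}(S)=\{h\neq0\}$, and this set is an unramified covering of $S$, then $S$ is principal.*

*Proof.* The product of the values of $h$ on a fibre of $\varphi$ is a nowhere zero holomorphic function on $S$ tending to $0$ at $\partial S$. It extends to the normalization of $\overline S$ and vanishes on the zero set of the conductor. A power of it therefore lies in the conductor, and so is holomorphic on $\overline S$. ∎

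We recall two facts from [BG, Theorems 4.2.2 and 5.2.2] about a flat family $C\to\Delta$ of reduced curves.

- The fibre $C_t$ is connected, and $b_1(C_t)=\mu(C_0)-\sum_z\mu(C_t,z)$.
- Suppose $C\supset T$ is smooth over $\Delta$ off $T$ and $e(C\setminus T)=0$. Then its normalization is a disjoint union of smooth germs with coordinates $(s,t)$, in which the preimage of $T$ is $\{s=0\}$.

We call a family that is smooth over $\Delta$ off $T$ and has such a normalization a *family of discs*. By Lemma 1, if a finite map makes $C\setminus T$ a covering of a stratum, that stratum is principal and has $e=0$.

**Lemma 2.** *If $S$ is principal with function $h$ and $e(S)=0$, then $h$ has no critical points on $S$.*

*Proof.* Let $d=\dim S_t$. If $d=0$ then $S$ is empty, so assume $d\ge1$. By curve selection, $h$ has no critical points on $S_0$. By (A), critical points do not accumulate on $\partial S_0\setminus\{0\}$. They therefore lie on a curve through the origin.

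Take $|t|\ll\eta\ll\varepsilon$. By (A), the levels $S_t\cap\{h=c\}$ with $0<|c|\le\eta$ are transverse to $\partial\mathbb B$. Thus $h$ is a proper fibration over the punctured disc, apart from finitely many critical points $z$, and
$$\chi_c\big(S_t\cap\{|h|\le\eta\}\big)=(-1)^d\sum_z\mu(h|_{S_t},z).$$
The number $\chi_c(S_t\cap\{|h|>\eta\})$ is independent of $t$ by Ehresmann's theorem. It vanishes at $t=0$, because $\chi_c(S_0)=0$ by the conic structure. Hence $e(S)=(-1)^d\sum_z\mu(h|_{S_t},z)$. ∎

### Tubes

The following device is in the spirit of Timourian [Ti]. For $0<\kappa<\varepsilon/2$, a *$\kappa$-tube* for $Z$ is a smooth function $\rho\ge0$ on $\Omega$ such that:

- $\rho<1$ on $T$;
- $Z\cap\{\rho\le1\}\subset\{|y|<\kappa\}$;
- $\rho$ has no critical point with value $1$ on any stratum of $Z$.

We say that $Z$ *has tubes* if, for one fixed $\Omega$, it has a $\kappa$-tube for every $\kappa$. The set $T$ has tubes: take $\rho=0$.

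Suppose $Z'=Z\sqcup S$, where $Z\supset T$ is a closed union of strata and $S$ is principal. By the Nullstellensatz, a power of $h$ lies in $I(\overline S)+I(Z)$. We may therefore choose $h$ so that
$$Z=Z'\cap\{h=0\}.\tag{1}$$

**Lemma 3.** *In this situation, if $Z$ has tubes and $e(S)=0$, then $Z'$ has tubes.*

*Proof.* Let $\rho$ be a $\kappa$-tube for $Z$. By (A) and compactness, there are $\eta,\delta>0$ such that:

- $Z'\cap\{\rho\le1,\ |h|\le\delta\}\subset\{|y|<\kappa\}$;
- $d\rho$ is nonzero on $T^v_zS\cap\ker dh$ whenever $z\in S$, $1-\eta\le\rho(z)\le1$ and $|h(z)|\le\delta$.

Choose a smooth function $\beta$ that vanishes on $(-\infty,1-\eta]$, has positive derivative elsewhere, and has $\beta(1)=1$. Put
$$\rho'=\beta(\rho)+|h|^2/\delta^2 .$$
The first two tube conditions hold, and so does the third along $Z$.

Let $z\in S$ with $\rho'(z)=1$. If $\rho(z)>1-\eta$, then $d\rho'$ is nonzero on $T^v_zS\cap\ker dh$. Otherwise $d\rho'=d|h|^2/\delta^2$ at $z$, which is nonzero on $T^v_zS$ by Lemma 2. ∎

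Recall that a $\mu$-constant family of ICIS along $T$ is smooth over $\Delta$ off $T$ and has contractible fibres.

**Lemma 4.** *A $\mu$-constant family $Z$ of ICIS of dimension at least three, with the single stratum $M=Z\setminus T$, has tubes.*

*Proof.* We may assume that $|y|$ has no critical points on $M_0$ or on $M\cap\{|y|\ge\varepsilon/2\}$, and that $Z$ is Whitney regular along $T\setminus\{0\}$.

Fix $t_0\ne0$ and a small $\delta$ which is a Milnor radius for all $t$ near $t_0$. We argue as in [LR, Pa]. Both ends of the shell $Z_{t_0}\cap\{\delta\le|y|\le\varepsilon/2\}$ are simply connected [Ha], and $Z_{t_0}$ is contractible. By van Kampen's theorem and excision, the shell is a simply connected $h$-cobordism. Its dimension is at least six, so it is a product.

Over a neighbourhood of $t_0$ we thus obtain a smooth function $r:M\to(0,\varepsilon]$ without critical points. It equals $|y|$ near $T$ and on $\{|y|\geq\varepsilon/2\}$, and is less than $\varepsilon/2$ on $\{|y|<\varepsilon/2\}$.

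Put $K=M\cap\{|y|\ge\kappa\}$ and $O=M\cap\{|y|>3\varepsilon/4\}$. We construct a fibre-preserving diffeomorphism $\phi$ of $M$, equal to the identity near $T$, with $\phi(K)\subset O$.

Over a neighbourhood of $t=0$, the function $r=|y|$ has no critical points on $\{|y|\ge\kappa/2\}$. Choose $\beta\ge0$ compactly supported in $(\kappa/2,\varepsilon)$ and positive on $[\kappa,3\varepsilon/4]$. Lift $\beta(r)\partial_r$ to a vertical vector field. Follow its flow for a time given by a nonnegative bump function of $t$ that is large near $0$. This maps $O$ into $O$, and moves $K$ into $O$ over a smaller neighbourhood of $0$.

Cover the rest of $\Delta$ by finitely many neighbourhoods of points $t_0\ne0$ as above. Repeat the operation on each in turn, using its function $r$ and the current image of $K$. The composite is $\phi$.

A smooth nonnegative extension of $\big(4|y\circ\phi|/3\varepsilon\big)^2$ to $\Omega$ is a $\kappa$-tube. ∎

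**Proposition 5.** *A stratified family $Z$ that has tubes is topologically trivial along $T$.*

*Suppose also that $Z=\Omega$ is the target of a finite unfolding $F$ with $F^{-1}(T)=T$. Assume that the preimages of the strata form a Whitney stratification, and that each is a covering of its image. Then $F$ is topologically trivial.*

*Proof.* Choose tubes $\rho_i$ such that the neighbourhoods $N_i=Z\cap\{\rho_i\le1\}$ satisfy $N_{i+1}\subset\{\rho_i<1\}$ and shrink to $T$. Refine the stratification off $T$ by the disjoint hypersurfaces $\{\rho_i=1\}$. The result is a locally finite Whitney stratification on which $t$ is a submersion.

Lift the two real coordinate fields of $\Delta$ to controlled vector fields [GWPL, Chapter II]. Their flows preserve the compact shells between consecutive hypersurfaces, so they trivialize $N_1\setminus T$. They preserve every $N_i$, so the trivialization and its inverse extend continuously over $T$.

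In the second situation, $F$ is a Thom map off $T$, being a local diffeomorphism on each stratum. The controlled fields lift to the source, as in the second isotopy lemma. The lifted flows preserve the sets $F^{-1}(N_i)$, which shrink to the source axis. Hence they too extend continuously. ∎

## 3. Equimultiplicity

We use the following theorem [BP, Theorem 1.1]: *a continuous family of function germs with constant finite Milnor number has constant multiplicity.* We reduce to it by iterating the Lê–Iomdin device of adding a high power of a function.

**Proposition 6.** *Let $\Omega$ be a stratified family whose open stratum is $\{g\ne0\}$. If every stratum is principal and has $e=0$, then $\operatorname{ord}_0g_t$ is constant.*

*Proof.* Write $d_y$ for the differential at fixed $t$. For a closed union of strata $Z\supset T$, call a holomorphic function $G$ *adapted to $Z$* if, near the origin:

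(a) $\{d_yG=0\}\subset Z$;

(b) at any point $z$ of a stratum $S'\subset Z$, every limit of $d_yG/|d_yG|$ annihilates $T^v_zS'$.

By Lemma 2 and (A), $g$ is adapted to $\{g=0\}$.

**Claim.** Let $Z'=Z\sqcup S$ and $h$ be as in (1). If $G$ is adapted to $Z'$, then $G'=G+h^a$ is adapted to $Z$ for all large $a$.

The Łojasiewicz inequality gives constants $C,b>0$ and $0<\theta\le1$ such that, for $z$ near the origin, $z'\in S$ and unit vectors $w\in T^v_{z'}S$,
$$\operatorname{dist}(z,Z')\le C|d_yG(z)|^\theta,\qquad |h(z')|^b\le C\,\big\|dh|_{T^v_{z'}S}\big\|,\tag{2}$$
$$|h(z')|\,|d_yG(z)w|\le C|z-z'|^\theta\,|d_yG(z)|.\tag{3}$$
The inequalities (2) come from (a) and Lemma 2. For (3), take the compact subanalytic closure of the set of tuples $(z,\xi,z',w)$ with $\xi=d_yG(z)/|d_yG(z)|$. By (b), the function $|h(z')||\xi(w)|$ vanishes on it wherever $z=z'$.

Choose $a$ with $\theta^2(a-2)\ge b+3$, and shrink the neighbourhood so that $|h|$ is small. If $d_yG$ and $h$ both vanish at $z$, then $z\in Z$ and $d_yG'(z)=0$. Every other point lies in one of two regions.

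*Region I: $d_yG(z)\neq0$ and $|d_yG(z)|\ge|h(z)|^{a-2}$.* Here $|d_yG'-d_yG|=O(|h|\,|d_yG|)$. So $d_yG'\ne0$, and its limit directions along $Z$ are limit directions of $d_yG$.

*Region II: $|d_yG(z)|<|h(z)|^{a-2}$.* Let $z'\in Z'$ be nearest to $z$. By (2), $|z-z'|\le C|h(z)|^{\theta(a-2)}$. Thus $h(z')/h(z)$ is close to $1$, and $z'\in S$. By (3), for unit vectors $w\in T^v_{z'}S$,
$$d_yG'(z)w=a\,h(z)^{a-1}\,dh(z')w+O(|h(z)|^{a+b}).\tag{4}$$
Together with (2), this gives $|d_yG'(z)|\ge c|h(z)|^{a+b-1}>0$ for a constant $c>0$.

Now let $z_\nu$ in Region II tend to a point $z$ of a stratum $S'\subset Z$. By (A), any unit vector of $T^v_zS'$ is a limit of unit vectors $w_\nu\in T^v_{z'_\nu}S\cap\ker dh$. By (4),
$$|d_yG'(z_\nu)w_\nu|/|d_yG'(z_\nu)|=O(|h(z_\nu)|)\to0.$$
This proves the claim.

Remove the strata of $\{g=0\}$ one at a time, in order of decreasing dimension. We obtain a function
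$$G=g+\sum_jh_j^{a_j}$$
adapted to $T$, with $h_j|_T=0$ and $a_j>\operatorname{ord}_0g_0$. In a fixed ball, $G_t$ has no critical point other than $0$, so $\mu(G_t,0)$ is finite and constant. By [BP], $\operatorname{ord}_0G_t$ is constant, and it equals $\operatorname{ord}_0g_t$. ∎

## 4. Families of surfaces

**Proposition 7.** *Let $X\to\Delta$ be a normal threefold germ with a section $T$, and let $Y\subset X$ be a reduced divisor. Assume that $X\setminus T$ and $Y\setminus T$ are smooth over $\Delta$, and that:*

1. *$X_t$ is $\mathbb Q$-acyclic, and $e(X\setminus(Y\cup T))=0$;*
2. *either $T\subset Y$, or $Y=\emptyset$ and $(X_t,0)$ is neither smooth nor a quotient singularity for $t\neq0$.*

*Then there is $h\in\mathcal O_X$ with $T\subset\{h=0\}=Y\cup H$, where $H$ is empty or a family of discs, and $H\cap Y\subset T$.*

The mechanism of Step 2 below, an Euler characteristic count on a log minimal model combined with the Bogomolov–Miyaoka–Yau inequality, appears in [OAI] for hypersurfaces without boundary. We need non-Gorenstein $X$, a boundary, and a different conclusion, and we use no result of [OAI].

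We use the following known results.

- The minimal model program (MMP) runs and terminates for $\mathbb Q$-factorial dlt threefold pairs projective over an analytic germ [KM, Fu1, DH]. A relatively nef log canonical divisor on such a pair is relatively semiample [Fu2, Theorem 1.10].
- Let $(E,C)$ be a projective log canonical surface pair with $C$ reduced and $K_E+C$ nef, and suppose $E\setminus C$ has quotient singularities. Then $(K_E+C)^2\le3\chi_{\rm orb}(E\setminus C)\le3\chi(E\setminus C)$ [Me, La].
- The Milnor fibre of a smoothing of a normal surface singularity has $b_1=0$ [GS]. Its Euler characteristic is therefore at least $1$.

*Proof.* We shrink $X$ freely. A *model* is a projective bimeromorphic morphism $\pi:W\to X$, with $W$ normal and $\mathbb Q$-factorial, which is an isomorphism over $U=X\setminus T$.

**Step 1. Every model carries an effective exceptional divisor $A$ with $-A$ relatively ample.**

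In this step take $\Delta$ open. Then $U$ is an oriented manifold with boundary $L\times\Delta$, where $L$ is the link of $X_0$. For every $t$ we have $H^*_c(U_t;\mathbb Q)=H^*(X_t,0;\mathbb Q)=0$. The Leray spectral sequence gives $H_c^*(U;\mathbb Q)=0$. By Lefschetz duality, restriction is an isomorphism
$$H^2(U;\mathbb Q)\cong H^2(L;\mathbb Q).$$

Let $\mathcal L$ be relatively ample on $W$. Its restriction to $L$ extends over a resolution of $X_0$. The intersection form of that resolution is nondegenerate, so $c_1(\mathcal L)$ vanishes rationally on $L$, and hence on $U$.

On a resolution of $W$ that is an isomorphism over $U$, the class $c_1(\mathcal L)$ is therefore a rational combination of divisors lying over $T$. Pushing forward and using the negativity lemma, we get $\mathcal L\equiv-A$ with $A$ exceptional and effective.

Every contracted curve has negative intersection with $A$. So the exceptional locus of $\pi$ is exactly $\operatorname{Supp}A$.

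**Step 2. A log minimal model.**

Take a log resolution of $(X,Y+X_0)$ that is an isomorphism over $U$. As boundary take the reduced sum of the exceptional divisors and the strict transforms of $Y$ and $X_0$. The MMP over $X$ gives a model with a dlt pair $(W,\Theta)$ for which $N=K_W+\Theta$ is relatively semiample. Write
$$\operatorname{div}(t)=E_0+\sum_{i\ge1}m_iE_i,$$
where $E_0$ is the strict transform of $X_0$. The other $E_i$ are projective surfaces over the origin. We claim that
$$N^2\cdot E_i=0\qquad(i\ge1).\tag{5}$$

First, $\pi^{-1}(T)\subset\operatorname{Supp}(\Theta-E_0)$. For fibres of positive dimension this follows from Step 1. If $T\subset Y$, a one-point fibre lies on the strict transform of $Y$. In the other case of hypothesis 2, all fibres over $T$ have positive dimension, because a general $W_t$ has only quotient singularities.

Thus $W\setminus\Theta\cong X\setminus(Y\cup T\cup X_0)$. Let $e_p$ be the nearby Euler characteristic of $W\setminus\Theta$ at $p$. Then
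$$0=\int_{\pi^{-1}(0)}e_p\,d\chi.\tag{6}$$
A point $p\in\pi^{-1}(0)$ lies either on at least two components of $\Theta$, or in some $E_i^\circ$ with $i\ge1$. Here $E_i^\circ$ is $E_i$ minus the other components of $\Theta$.

Suppose $p$ lies on at least two components. If it lies on three, the pair has simple normal crossings at $p$. If it lies on two, pass to local index-one covers that make both Cartier. These covers are étale over the smooth locus, so the pair stays dlt. The two Cartier divisors then meet scheme-theoretically in a smooth curve, by dlt adjunction. Hence the cover is smooth and the divisors cross normally.

In either case $t$ becomes a nonconstant monomial in the boundary coordinates, of which there are at least two. The nearby fibre minus the boundary then has Euler characteristic zero. The cover is unramified off $\Theta$, so $e_p=0$.

To treat the sets $E_i^\circ$, substitute $t=\tau^k$ with $k$ divisible by all $m_i$, and normalize. The resulting finite map $\nu:\widetilde W\to W$ is crepant for the reduced preimage of $\Theta$, and $\operatorname{div}(\tau)$ is reduced. Over $E_i^\circ$ the pair is plt [KM, Proposition 5.20], with Cartier boundary $\operatorname{div}(\tau)$. There the special fibre is normal with quotient singularities, and the nearby fibres are smooth. The local nearby Euler characteristic is thus $1$ at smooth points and at least $1$ at the finitely many singular points.

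Let $E$ run over the normalizations of the components of $\nu^{-1}(E_i)$, $i\geq1$. Adjunction gives $\nu^*N|_E=K_E+C$, with $(E,C)$ log canonical. The divisor $C$ is the reduced preimage of $E_i\setminus E_i^\circ$, which has pure dimension one by $\mathbb Q$-factoriality. Now (6) gives
$$0\ \ge\ \sum_E\chi(E\setminus C)\ \ge\ \tfrac13\sum_E(K_E+C)^2.$$
Each square is nonnegative, so (5) follows.

**Step 3. Removing the divisors over the origin.**

Let $W\to W^c$ be the morphism over $X$ defined by $N$. By (5), it contracts every $E_i$ with $i\ge1$.

Run the $(N-\epsilon E_0)$-MMP over $X$ for small rational $\epsilon>0$. By the bound on lengths of extremal rays, each step is $N$-trivial, so this is also an MMP over $W^c$. On its output $W'$, the transform of $\sum_{i\ge1}m_iE_i\sim-E_0$ is effective, exceptional over $W^c$, and nef over $W^c$. By the negativity lemma it is zero.

Thus $W'$ is a model with reduced special fibre $W'_0$, and every component of its reduced exceptional divisor $D$ dominates $T$. Let $Y'$ be the strict transform of $Y$. The pair $(W',W'_0+D+Y')$ is crepant to $(W,\Theta)$, hence log canonical.

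The fibre $P$ over the origin is a point or a curve contained in $W'_0\cap D$. In the second case, take a transverse surface section at a general point of a component of $P$. A log canonical surface pair has at most two reduced boundary branches at a point. If it has two, it is a cyclic quotient with its toric boundary [KM, Theorem 4.15]. One branch, that of $W'_0$, is Cartier, so the surface is smooth.

Therefore, outside a finite subset of $P$, the threefold $W'$ is smooth, $W'_0$ and $D$ are smooth and cross normally, and $Y'$ is absent.

**Step 4. The function.**

By Step 1, choose an effective exceptional $A$ such that $-l(A+Y')$ is relatively very ample for some $l>0$. A general section of this divisor is a function $h\in\mathcal O_X$ with
$$\operatorname{div}_{W'}(h)=l(A+Y')+H'.$$
The divisor $H'$ avoids the finite subset above and meets $P$ transversally. At each point of $H'\cap P$ there are coordinates $(s,v,t)$ with $D=\{s=0\}$ and $H'=\{v=0\}$. After shrinking $X$, the divisor $H'$ is the disjoint union of these germs, and it misses $Y'$. Its image is the required $H$. ∎

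**Corollary 8.** *If $X$ is a $\mu$-constant family of two-dimensional ICIS, then some $h\in\mathcal O_X$ has a family of discs $H\supset T$ as its zero set.*

*Proof.* The space $X$ is normal and its fibres are contractible. Proposition 7 applies with $Y=\emptyset$, unless $(X_t,0)$ is smooth or a rational double point.

In that case the Milnor lattices of $(X_t,0)$ and $(X_0,0)$ agree, because $X_t$ is contractible. Both are therefore negative definite. The formula $2p_g=\mu_0+\mu_+$ [Du] shows that $X_0$ is smooth or a rational double point. A $\mu$-constant deformation of such a germ is analytically trivial, and we take $h$ independent of $t$. ∎

*Proof of Corollary C.* The strata $H\setminus T$ and $X\setminus H$ are principal with $e=0$. Apply Lemma 3 twice, then Proposition 5. ∎

## 5. Unfoldings

Let $V=\{g=0\}$ be the image of $F$, with $g$ reduced. Write $\mu_I(f_t;y)$ for the image Milnor number of the multigerm of $f_t$ over $y$. We use three facts, valid in corank one and for $n<15$.

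- A finitely determined multigerm has $\mu_I=0$ if and only if it is stable [GN2].
- The fibre $V_t$ is homotopy equivalent to a bouquet of $n$-spheres, and by [GN1]
$$\mu_I(f)=b_n(V_t)+\sum_y\mu_I(f_t;y).\tag{7}$$
- Where $f_t$ is stable, $F$ is locally analytically trivial. There the stable types give Whitney stratifications of source and target, $t$ is a submersion on each stratum, and $F$ is a covering over each stratum of $V$ [MN].

### Proof of (2)⇒(1) in Theorem A

Topological triviality gives $F^{-1}(T)=T$ and $b_n(V_t)=0$. By (7), it suffices to prove that $\mu_I(f_t;y)=0$ for $y\ne0$.

The local complement of $V_t$ at $y$ is homotopy equivalent to that of $V_0$ at some point $y'\neq0$. Near $y'$, the hypersurface $V_0$ is a product with a complex line. Hence this complement has the homotopy type of a complex of dimension at most $n$.

The Milnor fibre $M$ of $g_t$ at $y$ is homotopy equivalent to an infinite cyclic cover of this complex. Thus $H_n(M;\mathbb Q)$ is a finite-dimensional submodule of a free $\mathbb Q[s^{\pm1}]$-module, and so is zero.

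On the other hand, $\mu_I(f_t;y)$ is the sum of the Milnor numbers of the critical points, off the zero level, of the equation of a stable perturbation. Their vanishing cycles span a direct summand of $H_n(M)$ of that rank [Sie]. Hence $\mu_I(f_t;y)=0$. ∎

### Reduction of the remaining statements

From now on $\mu_I(f_t)$ is constant. It is positive, so every $f_t$ is unstable at $0$. By Mayer–Vietoris, adding branches cannot decrease $\mu_I$, so $\mu_I(f_t;0)\ge\mu_I(f_t)$. By (7), $V_t$ is contractible and $f_t$ is stable over $V_t\setminus\{0\}$. In particular, the open stratum $\{g\ne0\}$ is principal with $e=0$.

Put $m_t=\dim_{\mathbb C}\mathcal O_n/f_t^*\mathfrak m_{n+1}\mathcal O_n$.

**Proposition 9.** *We have $F^{-1}(T)=T$. After possibly splitting one stratum of fibre dimension two along a family of discs, every stratum is principal and has $e=0$, with at most one exception $S_*$.*

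*The exception can occur only when $f$ has corank one and $m_t$ is constant. In that case $S_*\cup T$ is closed and is a $\mu$-constant family of ICIS of dimension at least three.*

*Proof of Theorems A and B from Proposition 9.* Start with $T$, or with $S_*\cup T$, which has tubes by Lemma 4. Add the remaining strata in order of increasing dimension. By Lemma 3, $\Omega$ has tubes. By Proposition 5, $F$ is topologically trivial.

If there is no exception, Proposition 6 gives Theorem B. If there is one, then $f_t$ has corank one, so the multiplicity of its image is $m_t$, which is constant. ∎

## 6. Proof of Proposition 9 in corank one

Choose coordinates with $f_t(x,u)=(x,p(x,u,t),q(x,u,t))$, where $x\in\mathbb C^{n-1}$ and $\operatorname{ord}_up(0,u,0)=m_0$.

The multiple point space $D^k$ is defined in the variables $(x,u_1,\dots,u_k,t)$ by the divided differences $p[u_1,\dots,u_j]$ and $q[u_1,\dots,u_j]$, for $2\le j\le k$. A point lies in $D^k$ exactly when the divisor $\sum[u_i]$ is contained in a scheme-theoretic fibre of $f_t$. In particular, $0\in D^k(f_t)$ exactly when $k\le m_t$.

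For a set partition $Q$ of $\{1,\dots,k\}$ into blocks of sizes $k_1,\dots,k_r$, define $D^k_Q\subset D^k$ by equating the $u_i$ within each block. Put
$$d_Q=n+1+r-2k,\qquad a_Q=\prod_i(k_i-1)! .$$

We use the results of Marar and Mond [MM]. A germ is stable exactly when all its nonempty $D^k$ are smooth of the expected dimension. For a finitely determined germ, a nonempty $D^k_Q$ with $d_Q\ge0$ is an ICIS of dimension $d_Q$, and a stable perturbation turns it into its Milnor fibre. If $d_Q<0$, it becomes empty under a stable perturbation.

**Step 1. The multiple point spaces are $\mu$-constant.**

This step is essentially known [Mar, Ho, GN1]; we include the argument.

Compute the Euler characteristic of the image of a stable perturbation using $1=\sum_{k\ge1}(-1)^{k-1}\binom jk$, where $j\geq1$ is the number of preimages. Count tuples of distinct points by Möbius inversion over partitions; the coefficients are $(-1)^{k-r}a_Q$. This gives
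$$\mu_I(f_t)=\sum_{k=2}^{m_t}\frac1{k!}\Big(c_k+\sum_{Q:\,d_Q\ge0}a_Q\,\mu\big(D^k_Q(f_t),0\big)\Big),\tag{8}$$
where $c_k=\sum_{d_Q\ge0}(-1)^{d_Q}a_Q$. In dimension zero, $\mu$ means length minus one.

Since $\sum_Qa_Qs^{k-r}=\prod_{j=1}^{k-1}(1+js)$, the number $c_k$ is the coefficient of $s^{n+1-k}$ in $\prod_{j=2}^{k-1}(1+js)$. So every term of (8) is nonnegative and upper semicontinuous. Hence the Milnor numbers with $k\le m_t$ are constant, and those with $m_t<k\le m_0$ vanish at $t=0$.

Suppose $k=m_t+1\le\min(m_0,n+1)$ for $t\ne0$. Then $D^k(f_0)$ is smooth, so its equations have independent differentials. The equations of $D^j$, $j<k$, are among them. Thus $D^j(f_t)$ is smooth for all $j\le m_t$, and $f_t$ is stable, a contradiction. Therefore
$$\min(m_t,n+1)\ \text{ is constant.}\tag{9}$$

Every nonempty $D^k_Q$ with $d_Q\ge0$ has $k\le n+1$. It is consequently a $\mu$-constant family of ICIS along $T$, and
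$$e(D^k_Q\setminus T)=0.\tag{10}$$
If $d_Q=0$, it equals $T$ as a set.

Suppose $f_t(0,u)=0$ with $u\ne0$. Then $(0;0,\dots,0,u)\in D^k(f_t)$ for $k=\min(m_t,n)+1$, so $k\le m_0$. If $k=n+1$, this contradicts $D^{n+1}=T$. Otherwise it contradicts (9). Hence $F^{-1}(T)=T$.

**Step 2. The strata.**

A stable type of corank at most one is determined by the lengths $(k_1,\dots,k_r)$ of the points in the fibre. Let $S$ be the corresponding nonempty stratum, and let $Q$ have these block sizes. Then $\dim S_t=d_Q\ge1$.

The finite map $D^k_Q\to\Omega$ has a constant number of preimages over each stratum. It is a covering over $S$, and every other stratum in its image has smaller dimension. By (10) and induction on dimension, $e(S)=0$.

Let $v_1,\dots,v_r$ be the block coordinates on $D^k_Q$, and put $\omega(u)=\prod_i(u-v_i)^{k_i}$. On $D^k_Q$ the quotients
$$P=\frac{p(x,u,t)-p(x,v_1,t)}{\omega(u)},\qquad R=\frac{q(x,u,t)-q(x,v_1,t)}{\omega(u)}$$
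are holomorphic, and $P$ is $u$-regular of order $m_0-k$. Let $\operatorname{Res}(P,R)$ be the product of the values of $R$ at the roots of the Weierstrass polynomial of $P$. Put
$$h=\operatorname{Res}(P,R)\prod_{i<j}(v_i-v_j).$$

The function $h$ is nonzero exactly when the $v_i$ are distinct and $\sum k_i[v_i]$ is the whole fibre. It vanishes on $T$ unless $r=1$ and $k=m_t$ for $t\ne0$. Apart from that case, $\{h\neq0\}$ is the preimage of $S$, and $S$ is principal by Lemma 1.

In the remaining case, $d_Q\ge1$ gives $m_t\le n$, so $m_t=m_0$ by (9). The equation $\partial_u^{m_0-1}p=0$ expresses $v_1$ as a holomorphic function of $(x,t)$. Hence $D^k_Q$ embeds in the target, with image $S\cup T$. There are three possibilities.

- If $d_Q=1$, then $S\cup T$ is a family of discs, so $S$ is principal.
- If $d_Q=2$, then Corollary 8 splits $S$ into two principal strata with $e=0$.
- If $d_Q\ge3$, then $S$ is the exception $S_*$. ∎

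## 7. Proof of Proposition 9 for $n\le3$ and corank at least two

Here $m_0\ge3$. The possible stable types are $A_0^j$ ($j\le4$ immersed sheets in general position), the cross-cap type $A_1$, and $A_0A_1$. Put
$$e_j=e(A_0^j),\qquad c=e(A_1),\qquad b=e(A_0A_1),\qquad r=\#f_t^{-1}(0)\quad(t\ne0).$$
The numbers $e_4$ and $b$ count points if $n=3$, and are zero if $n=2$.

We use the following facts from [MP]. At a target point whose fibre has length $m$, the module $F_*\mathcal O$ has an $m\times m$ presentation matrix with entries in the maximal ideal. Let $\mathcal F_i$ be its Fitting ideals.

- The pull-back of $\mathcal F_1$ is the conductor. It is generated by a function $\lambda$ defining the double point hypersurface $D$ in the source.
- The scheme $V(\mathcal F_2)$ has codimension at most three, and is Cohen–Macaulay when its codimension is three.

In particular, $\lambda_t$ is singular at every point of a fibre of length at least three. A monogerm of length two has the form $(x,u^2,u\,\psi(x,u^2))$, with $\lambda=\psi(x,u^2)$, and it is stable exactly when $\lambda$ is nonsingular. So the nonsingular zeros of $\lambda_t$ are exactly the points over $A_0^2\cup A_1$.

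**Step 1. All Euler characteristics vanish.**

We use A'Campo's theorem [AC], as in Lê's proof that an isolated singularity cannot split within one fibre. It says that the Lefschetz number of the local monodromy of a function is $1$ at a nonsingular zero and $0$ at a singular zero.

By Lemma 2, $g_t$ has no critical points off $V_t$. Its fibration in $\mathbb B$ over a small circle is therefore isomorphic to the Milnor fibration of $g_0$, whose Lefschetz number is $0$. This number is also the Euler integral over $V_t$ of the local Lefschetz numbers, which is $e_1$. So $e_1=0$.

The complement of $D$ in the source is isomorphic to the stratum $A_0$. Apply Lemma 2 to it, treating any extra branches of $F^{-1}(T)$ as strata. The same argument, applied to $\lambda_t$, gives
$$2e_2+c=0.$$
Since $V_t$ and the source are contractible, we also have
$$e_2+e_3+e_4+c+b=0,\qquad 2e_2+3e_3+4e_4+c+2b=1-r.$$
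Eliminating $e_2$ gives
$$3e_3=1-r-4e_4-2b,\qquad 3(c+b)=2(r-1)+2e_4+b.\tag{11}$$

If $n=2$, then $e_3\ge0$, so $r=1$.

If $n=3$, consider the ramification locus $\Sigma\supset T$. It is determinantal of the expected codimension two, and is reduced at cross-caps. It is therefore a flat family of reduced curves, and $\Sigma_t$ is connected. Hence $c+b\le\chi(\Sigma_t)-1\le0$, and (11) gives $r=1$ and $e_4=b=0$.

In both cases we conclude that
$$r=1,\qquad e_1=e_2=e_3=e_4=b=c=0 .$$
So $F^{-1}(T)=T$, every stratum has $e=0$, and no stratum has fibre dimension zero.

The stratum $A_0$ is principal, by Lemma 1 applied to $\lambda$. If $n=2$, then $D$ is a family of discs and $D\setminus T$ covers $A_0^2$, which completes the proof. Assume from now on that $n=3$.

**Step 2. The curve strata.**

Since $c=0$, $\Sigma$ is a family of discs, so $A_1$ is principal.

The scheme $C=V(\mathcal F_2)$ is a flat family of reduced curves, and $C\setminus T$ is the stratum $A_0^3$. We claim that $T\subset C$.

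Suppose not. Then $C_t$ is smooth and connected with Euler characteristic zero, so $\mu(C_0)=1$ and $C_0$ is a node. If $m_0\ge4$, then $\mathcal F_2\subset\mathfrak m^2$ and $C_0$ has embedding dimension four, which is impossible. If $m_0=3$, then $F_*\mathcal O$ restricts on $C$ to a locally free algebra of rank three. Its discriminant vanishes at the origin, hence along a curve. This is also impossible, since every point of $C\setminus\{0\}$ is an ordinary triple point.

Thus $C$ is a family of discs, and $A_0^3$ is principal.

**Step 3. The double point stratum.**

Let $D^2$ be Mond's space of ordered double points of $F$ [MN]. It is a Cohen–Macaulay threefold, smooth over $\Delta$ off $T$, and hence normal.

The quotient $X=D^2/S_2$ is normal. It is smooth over $\Delta$ off $T$, because $S_2$ acts as a reflection at cross-caps. Let $Y\supset T$ be the reduced preimage in $X$ of the closures of the two curve strata. Then $Y\setminus T$ is smooth over $\Delta$, and $X\setminus Y$ maps isomorphically onto $A_0^2$. In particular, $e(X\setminus Y)=0$.

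It remains to check that $X_t$ is $\mathbb Q$-acyclic. Since $\lambda_t$ has no critical points off $D_t$, the fibre $D_t$ is contractible [Sie]. The projection $D^2_t\to D_t$ is a homeomorphism away from the preimages of $C_t$. Each of these two preimages is a finite union of discs joined at their centres, so both are contractible. Hence $D^2_t$ is acyclic, and its quotient $X_t$ is $\mathbb Q$-acyclic.

Proposition 7 now gives $h$ and $H$. Split $A_0^2$ into the image of $H\setminus T$ and its complement. Both pieces have $e=0$, and both are principal by Lemma 1. This proves Proposition 9, and with it Theorems A and B. ∎
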